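\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[hidelinks]{hyperref}
\usepackage[a4paper,hmargin=3cm]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ML}{\mathcal{L}}
\newcommand{\re}{\operatorname{Re}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\title{A Sharp Contrast Threshold for the Monge-Amp\`ere Equation\\ in Composite Media}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove an interior $C^{1,1}$ estimate for convex solutions of $\det D^2u=f$ in the plane when $f$ is piecewise H\"older continuous with $C^{1,\gamma}$ interfaces and $\sup f/\inf f<\cot^4\frac{\pi}{4+2\gamma}$. The estimate does not depend on the distances between the interfaces, which may touch. The Hessian is H\"older continuous in each layer.

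The bound on the contrast is optimal. For smooth interfaces it equals $9$, and at this value two tangent parabolas produce an unbounded Hessian. In higher dimensions the estimate holds for small contrast and fails for large contrast.

This determines the range of validity, for the planar Monge-Amp\`ere equation, of the estimate of Li and Vogelius, which for linear equations holds at every finite contrast.
\end{abstract}

\section{Introduction}
A strictly convex solution of the Monge-Amp\`ere equation
\begin{equation}\label{MA}
\det D^2u=f
\end{equation}
is locally $C^{2,\beta}$ when $f$ is positive and $C^\beta$, by a theorem of Caffarelli \cite{C90b}. If $f$ is only bounded between two positive constants, the Hessian is integrable \cite{DF13}, but Wang's examples \cite{W95} show that it can be unbounded. Between these two cases lie the densities of composite media, which are H\"older continuous on finitely many pieces and jump across the interfaces.

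For the linear equation $\operatorname{div}(aDv)=0$ such coefficients are well understood. In 2000 Bonnetier and Vogelius \cite{BV00} showed that $Dv$ stays bounded between two touching discs. In the same year Li and Vogelius \cite{LV00} proved a piecewise H\"older estimate for $Dv$ for arbitrary $C^{1,\gamma}$ inclusions, with a constant independent of the distances between them. Li and Nirenberg \cite{LN03} extended it to systems, and Dong \cite{D12} treated laminates in divergence and nondivergence form. In all these results the contrast $\sup a/\inf a$ can be any finite number.

It is natural to ask whether the corresponding estimate for $D^2u$ holds for \eqref{MA}, that is, whether optimal transport maps in composite media are Lipschitz. To our knowledge this question has not been answered in either direction. We show that the answer depends on the contrast, and in the plane we find the exact threshold.

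We use the local model of \cite{LV00}. Write $x=(x',x_n)$, and let $0<\beta<1$ and $0<\gamma\le1$. Take functions $g_1\le\dots\le g_N$ on $\R^{n-1}$ with
\[
\sup|Dg_j|+[Dg_j]_\gamma\le M,
\]
where $[\,\cdot\,]_\gamma$ is the H\"older seminorm. Put $g_0=-\infty$, $g_{N+1}=+\infty$ and
\[
D_j=\{x:\ g_j(x')\le x_n<g_{j+1}(x')\},\qquad 0\le j\le N.
\]
We call $f$ a \emph{layered density of contrast $K$} if $f=f_j$ on $D_j$, where $f_j:\R^n\to[1,K]$ and $[f_j]_\beta\le M$. Nothing is assumed about the thickness of the layers. Solutions are understood in the Aleksandrov sense. Set
\[
K_\gamma=\cot^4\frac{\pi}{4+2\gamma}.
\]
This number increases from $1$ to $K_1=9$ as $\gamma$ goes from $0$ to $1$.

\begin{theorem}[Planar estimate]\label{thm:plane}
Let $\Omega\subset\R^2$ be a bounded convex domain and let $f$ be a layered density of contrast $K<K_\gamma$. Suppose $u\in C(\overline\Omega)$ is convex, solves \eqref{MA}, and vanishes on $\partial\Omega$. Then $u\in C^{1,1}_{\mathrm{loc}}(\Omega)$, and for every $\Omega'\Subset\Omega$,
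\begin{equation}\label{mainEstimate}
\|D^2u\|_{L^\infty(\Omega')}+\max_{0\le j\le N}[D^2u]_{\alpha;\,D_j\cap\Omega'}\le C.
\end{equation}
The exponent $\alpha>0$ depends only on $\beta,\gamma,K$. The constant depends in addition on $N,M,\Omega,\Omega'$.
\end{theorem}

In \eqref{mainEstimate} we mean that in each layer $D^2u$ agrees almost everywhere with a H\"older continuous function. The same estimate holds in every dimension when the contrast is close to one.

\begin{theorem}[Small contrast]\label{thm:small}
For every $n\ge2$ there is $K(n,\gamma)>1$ such that Theorem~\ref{thm:plane} holds in $\R^n$ for all layered densities of contrast $K\le K(n,\gamma)$. The constants also depend on $n$.
\end{theorem}

At contrast $K_\gamma$ the estimate fails.

\begin{theorem}[Critical contrast]\label{thm:example}
Let $n\ge2$ and $0<\gamma\le1$. For $\varepsilon\ge0$ let
\[
f^\varepsilon=1\ \text{ on }\ \{|x_n|>\varepsilon+|x_1|^{1+\gamma}\},\qquad f^\varepsilon=K_\gamma\ \text{ elsewhere}.
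\]
There is a bounded convex domain $\Omega\ni0$ such that the solutions $u^\varepsilon$ of $\det D^2u^\varepsilon=f^\varepsilon$ with zero boundary values satisfy
\[
u^0(0,x_n)=u^0(0)+c|x_n|^{1+\frac1{1+\gamma}},\quad c>0,
\qquad
\lim_{\varepsilon\to0}\|D^2u^\varepsilon\|_{L^\infty(B_r)}=\infty
\]
for every ball $B_r\Subset\Omega$ centered at the origin.
\end{theorem}

For $\gamma=1$ the interfaces are real analytic, so more smoothness does not raise the threshold above $9$. For $n\ge3$ the two theorems place the threshold between $K(n,\gamma)$ and $K_\gamma$. We do not determine it in that case.

\begin{corollary}[Optimal transport]\label{cor:transport}
Let $\rho$ be a layered density of contrast $K<K_\gamma$, restricted to a bounded domain $D\subset\R^2$. Let $\rho^*$ be a H\"older continuous density of the same mass on a bounded convex domain, with $\inf\rho^*>0$. Then the Brenier map from $\rho$ to $\rho^*$ is locally bi-Lipschitz in $D$.
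\end{corollary}

The proofs compare $f$ with a function of one variable, as is done for linear laminates in \cite{CKV86,LV00}. For \eqref{MA} the comparison has to be made on the sections of $u$. In a section of length $L$ and width $W$ the interfaces look like parallel hyperplanes only if $L^{1+\gamma}\ll W$, and the contrast decides how thin the sections can be. In the plane we find the optimal relation between $L$ and $W$ from the partial Legendre transform and an explicit barrier. The barrier and the singular solution are both glued from harmonic functions on four sectors, in the manner of Piccinini and Spagnolo \cite{PS72}. Jhaveri \cite{J19} found a related loss of regularity for optimal transport at $C^{1,\gamma}$ boundaries.

\section{The layers and their tangent planes}
Throughout, $\Omega'\Subset\Omega$ is fixed, $\delta=\gamma/(1+\gamma)$, and the constants $c,C>0$ depend only on the data in the theorems.

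We recall some facts from the theory of Caffarelli \cite{C90a,C90b,C91}; see also \cite[Chapter~4]{F17}. The solution $u$ is strictly convex and locally $C^{1,\alpha_0}$ for some $\alpha_0>0$, and it is smooth in $\Omega$ if $f$ is smooth. For $x_0\in\Omega'$ and $h\le h_0$, the section
\[
S_h=\{x:\ u(x)<u(x_0)+Du(x_0)\cdot(x-x_0)+h\}
\]
is compactly contained in $\Omega$ and has diameter at most $Ch^{\alpha_0}$. There is a linear map $T_h$ with $\det T_h=1$ such that
\begin{equation}\label{john}
B_{c_0\sqrt h}\subset T_h(S_h-x_0)\subset B_{C_0\sqrt h},
\end{equation}
where $c_0,C_0$ depend only on $n$ and an upper bound for $K$.

If $u_1,u_2$ have densities $F_1,F_2$ and the same constant boundary value on a convex domain $S$, then
\begin{equation}\label{stability}
\sup_S|u_1-u_2|\le C_n\operatorname{diam}(S)\,\|F_1-F_2\|_{L^1(S)}^{1/n}.
\end{equation}
Indeed, let $v$ have density $|F_1-F_2|$ and zero boundary values. Comparison gives $u_1+v\le u_2$ and $u_2+v\le u_1$, and Aleksandrov's estimate bounds $v$.

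\begin{lemma}\label{lem:slope}
There is $s:\R^n\to\R^{n-1}$ with $\sup|s|+[s]_\delta\le C$ and $s(x',g_j(x'))=Dg_j(x')$ for all $j$.
\end{lemma}

\begin{proof}
For $i<j$ the function $g=g_j-g_i$ is nonnegative. Taylor's formula in the direction $-Dg$ gives $0\le g-r|Dg|+2Mr^{1+\gamma}$ for all $r>0$. Hence $|Dg|\le Cg^\delta$. So $s$ is well defined on the union of the graphs. For $x$ on the graph of $g_i$ and $z$ on the graph of $g_j$,
\[
|Dg_i(x')-Dg_j(z')|\le M|x'-z'|^\gamma+C|g_i(z')-g_j(z')|^\delta\le M|x-z|^\gamma+C|x-z|^\delta.
\]
Since $|s|\le M$, it is $\delta$-H\"older on the union of the graphs. Extend each component to $\R^n$ with the same bounds.
\end{proof}

Given $x_0\in\Omega'$, we use the coordinates $(t,y)\in\R^{n-1}\times\R$ defined by
\begin{equation}\label{shear}
x=x_0+(t,\ y+s(x_0)\cdot t).
\end{equation}
This change of variables has determinant one and bounded norm, so it preserves the equation. We write $u(t,y)$ and $f(t,y)$ for the functions in these coordinates, and subtract an affine function so that $u(0)=0$ and $Du(0)=0$. Put $\bar f(y)=f(0,y)$.

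\begin{lemma}\label{lem:flat}
For $0<L,W\le1$ there is a set $Z\subset[-W,W]$ with $|Z|\le C(L^{1+\gamma}+LW^\delta)$ such that
\[
|f(t,y)-\bar f(y)|\le CL^\beta\qquad\text{for }|t|\le L,\ y\in[-W,W]\setminus Z.
\]
\end{lemma}

\begin{proof}
The interfaces are now graphs $y=G_j(t)$. The point $(0,G_j(0))$ lies at distance $|G_j(0)|$ from $x_0$, so Lemma~\ref{lem:slope} gives $|DG_j(0)|\le C|G_j(0)|^\delta$. For $|t|\le L$ it follows that
\[
|G_j(t)-G_j(0)|\le C\bigl(L^{1+\gamma}+L|G_j(0)|^\delta\bigr).
\]
If $(t,y)$ and $(0,y)$ lie in the same layer, the required bound holds. Otherwise $y$ lies between $G_j(0)$ and $G_j(t)$ for some $j$. The distance $d=|y-G_j(0)|$ then satisfies
\[
d\le C(L^{1+\gamma}+LW^\delta+Ld^\delta).
\]
By Young's inequality $CLd^\delta\le d/2+C'L^{1+\gamma}$. Thus $y$ lies in one of $N$ intervals of length $C(L^{1+\gamma}+LW^\delta)$, centered at the points $G_j(0)$.
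\end{proof}

Both estimates reduce to the behavior of the tangential gradient $D_tu$.

\begin{prop}\label{prop:reduction}
Suppose there is $\alpha>0$ with the following property. For every $\Omega'\Subset\Omega$ and every $x_0\in\Omega'$ there are a symmetric matrix $A$ of order $n-1$ and a vector $b\in\R^{n-1}$ such that
\begin{equation}\label{tangential}
|D_tu(t,y)-At-by|\le C|(t,y)|^{1+\alpha}\quad\text{for }|(t,y)|\le c,\qquad cI\le A\le CI,\quad |b|\le C.
\end{equation}
Then \eqref{mainEstimate} holds with exponent $\min\{\alpha,\beta,\delta\}$.
\end{prop}

\begin{proof}
At almost every $x_0$ the gradient $Du$ is differentiable and $\det D^2u=f$. At such a point, in the coordinates \eqref{shear},
\begin{equation}\label{schur}
D^2_tu=A,\qquad D_tu_y=b,\qquad u_{yy}=\frac{f(x_0)}{\det A}+b\cdot A^{-1}b.
\end{equation}
So $D^2u$ is locally bounded almost everywhere. By De Philippis and Figalli \cite{DF13}, $u\in W^{2,1}_{\mathrm{loc}}(\Omega)$. Hence $Du$ is locally Lipschitz, with the required bound.

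Let $\tau_i(x)=e_i+s_i(x)e_n$ for $i<n$. In the original coordinates, \eqref{tangential} provides bounded vectors $V_i(x)$ such that
\[
\tau_i(x)\cdot\bigl(Du(p)-Du(p')\bigr)=V_i(x)\cdot(p-p')+O(r^{1+\alpha}),\qquad p,p'\in B_{2r}(x).
\]
Let $|x-z|=r$ be small and take $p,p'\in B_r(x)$. Subtract the corresponding formula at $z$. Since $Du$ is Lipschitz and $s$ is $\delta$-H\"older, the left sides differ by at most $Cr^{1+\delta}$. Therefore $|V_i(x)-V_i(z)|\le C(r^\alpha+r^\delta)$. The entries $A_{ij}=\tau_j\cdot V_i$ and $b_i=e_n\cdot V_i$ are thus H\"older continuous functions of $x_0$. Now \eqref{schur} gives the estimate in each layer.
\end{proof}

\section{Interior \texorpdfstring{$C^{1,1}$}{C1,1} estimate in the plane}
In this section $n=2$, the point $x_0$ is fixed, and we use the coordinates \eqref{shear}. After increasing $K$ slightly we may assume $K>1$. Define $k$, $\vartheta\in(\pi/4,\pi/2)$ and $\mu\in(0,1)$ by
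\begin{equation}\label{parameters}
k=K^{1/4}=\tan\vartheta,\qquad (1+\mu)\vartheta=\frac\pi2.
\end{equation}
Then $K<K_\gamma$ is equivalent to $\mu>1/(1+\gamma)$.

\subsection{The partial Legendre transform}
There is a fixed $r_0>0$ such that $u(\pm r_0,0)\ge c$ and $u$ is uniformly Lipschitz on $B_{2r_0}$. Hence, for $z=(\xi,y)$ in a fixed ball $B_{R_0}$, the function $t\mapsto u(t,y)-\xi t$ has a unique minimum point $X(\xi,y)$ in $(-r_0,r_0)$. It is characterized by
\[
u_t(X(\xi,y),y)=\xi.
\]
The function $X$ is continuous, increasing in $\xi$, and vanishes at the origin. It is the $\xi$-derivative of the partial Legendre transform of $u$, a classical tool in two dimensions \cite{S90}.

\begin{lemma}\label{lem:legendre}
The function $X$ belongs to $H^1_{\mathrm{loc}}(B_{R_0})$ and is a weak solution of
\begin{equation}\label{linear}
(aX_\xi)_\xi+X_{yy}=0,\qquad a(\xi,y)=f(X(\xi,y),y)\in[1,K].
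\end{equation}
\end{lemma}

\begin{proof}
Suppose first that $f$ is smooth, and put $w=\xi X-u(X,y)$. Then $w_\xi=X$, $w_{\xi\xi}=1/u_{tt}$ and $w_{yy}=-f/u_{tt}$. So $aX_\xi+w_{yy}=0$, and we differentiate in $\xi$.

In general, approximate $f$ in $L^1(\Omega)$ by smooth densities $F_i$ with values in $[1,K]$. By \eqref{stability} the solutions converge uniformly. By strict convexity the corresponding functions $X_i$ converge pointwise to $X$. They are bounded in $H^1_{\mathrm{loc}}$ by Caccioppoli's inequality. Let
\[
P_i(t,y)=\int_0^tF_i(\sigma,y)\,d\sigma,\qquad P(t,y)=\int_0^tf(\sigma,y)\,d\sigma.
\]
The equation for $X_i$ reads $\partial_\xi^2[P_i(X_i,y)]+\partial_y^2X_i=0$. These primitives are uniformly Lipschitz in $t$, and $\int\sup_{|t|\le r_0}|P_i-P|\,dy\to0$. So the equation passes to the limit. For almost every $y$ the function $X(\cdot,y)$ is monotone and absolutely continuous, which gives $\partial_\xi[P(X,y)]=aX_\xi$.
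\end{proof}

Write $\phi=X_\xi\ge0$ and $\ML=a\partial_\xi^2+\partial_y^2$. Testing \eqref{linear} with $\psi_\xi$ gives
\begin{equation}\label{adjoint}
\int\phi\,\ML\psi=0\qquad\text{for every }\psi\in C^{1,1}_c(B_{R_0}).
\end{equation}
Let $\|v\|_{p;R}=\bigl(|B_R|^{-1}\int_{B_R}|v|^p\bigr)^{1/p}$ and $m(R)=\|\phi\|_{1;R}$. Since $X$ is bounded and monotone in $\xi$, we have $m(R_0)\le C$. Since $u_t$ is H\"older continuous,
\[
X(\xi_2,y)-X(\xi_1,y)\ge c(\xi_2-\xi_1)^{1/\alpha_0}\qquad(\xi_1<\xi_2).
\]
Thus $m(R)$ has a positive lower bound for each fixed $R$.

Doubling and reverse H\"older inequalities for nonnegative solutions of \eqref{adjoint} go back to Fabes and Stroock \cite{FS84}. We need the following form.

\begin{lemma}\label{lem:reverse}
There is $q=q(K)>2$ such that for $R\le R_0/8$ and suitable numbers $\sigma_R$,
\begin{equation}\label{reverse}
m(2R)\le Cm(R),\qquad \|DX-(0,\sigma_R)\|_{q;R}\le Cm(R).
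\end{equation}
\end{lemma}

\begin{proof}
For $\psi=(1-|z|^2)_+^2$ we have $\ML\psi\ge8|z|^2-4(K+1)(1-|z|^2)$ in $B_1$. This is at least $1$ for $1-c\le|z|\le1$. Rescaling $\psi$ and using \eqref{adjoint}, we get $m(R)\le Cm((1-c)R)$ for every $R<R_0$. Iteration gives the first inequality.

By \eqref{linear}, the distributional gradient of $X_y$ is $(\phi_y,-(a\phi)_\xi)$. On a ball $B$, Ne\v cas's inequality \cite{N66} bounds $\|v-\bar v\|_{L^2(B)}$ by $C\|Dv\|_{H^{-1}(B)}$, where $\bar v$ is the mean of $v$. If $\sigma$ is the mean of $X_y$ on $B$, it follows that
\[
\|DX-(0,\sigma)\|_{L^2(B)}\le C\|\phi\|_{L^2(B)}.
\]
The function $X-\sigma y$ also solves \eqref{linear}. Meyers's estimate \cite{M63} therefore gives $q>2$ with
\[
\|DX-(0,\sigma_R)\|_{q;R}\le C\|\phi\|_{2;2R}.
\]
The same holds with any center. In particular $\phi$ satisfies a reverse H\"older inequality from $L^2$ to $L^q$ on all balls. In such an inequality the exponent $2$ can be lowered to $1$ \cite[Section~6.4]{G03}. Hence $\|\phi\|_{2;2R}\le Cm(4R)\le Cm(R)$.
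\end{proof}

\subsection{The optimal H\"older exponent}
The next estimate uses only $1\le f\le K$. The example in Section~\ref{sec:example} shows that its exponent cannot be improved.

\begin{prop}\label{prop:holder}
For $|z|\le R_0/8$ one has $|X(z)|\le C|z|^\mu$.
\end{prop}

\begin{proof}
Put $d=1-\mu$ and define, with the principal branch of the power,
\[
H(\xi,y)=
\begin{cases}
\re\,(|y|+i\xi)^d,&|\xi|\le k|y|,\\
\re\,(|\xi|/k+iky)^d,&|\xi|\ge k|y|.
\end{cases}
\]
In each sector the argument of the complex number lies in $[-\vartheta,\vartheta]$. So $H$ is positive away from the origin, even in each variable, and homogeneous of degree $d$. At the point $(k,1)$ the two expressions agree. Their $\xi$-derivatives there are
\[
d\cos^\mu\vartheta\,\sin\mu\vartheta\qquad\text{and}\qquad dk^{-1}\cos^\mu\vartheta\,\cos\mu\vartheta.
\]
These agree as well, because $\mu\vartheta=\pi/2-\vartheta$. By homogeneity $H$ is locally $C^{1,1}$ away from the origin.

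Since $d-2=-(1+\mu)$ and $(1+\mu)\vartheta=\pi/2$, the power of order $d-2$ has nonnegative real part in each sector. In the first sector this gives $H_{\xi\xi}\ge0$, and $H_{yy}=-H_{\xi\xi}$. In the second it gives $H_{\xi\xi}\le0$, and $H_{yy}=-KH_{\xi\xi}$. Thus $\ML H$ equals $(a-1)H_{\xi\xi}$ or $(a-K)H_{\xi\xi}$, and in both cases
\[
\ML H\ge0.
\]

Let $R\le R_0/2$. On $B_R\setminus B_{R/2}$ we have $c_1R^d\le H\le c_2R^d$ and, by Euler's identity, $|DH|\ge cR^{d-1}$. Choose a smooth convex function $\Psi$ that vanishes on $[0,c_1R^d/2]$, with $0\le\Psi'\le1$ and $\Psi''\ge cR^{-d}$ on $[c_1R^d,c_2R^d]$. Let $\chi\ge0$ be a fixed cutoff in $B_{R_0}$, equal to one on $B_{R_0/2}$. Then
\[
\ML\bigl(\chi\Psi(H)\bigr)\ge\chi\Psi''(H)|DH|^2-C.
\]
By \eqref{adjoint}, the integral of $\phi$ over $B_R\setminus B_{R/2}$ is at most $CR^{2-d}=CR^{1+\mu}$. Summing over dyadic annuli gives $m(R)\le CR^{\mu-1}$.

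Now \eqref{reverse} gives $|\sigma_R-\sigma_{R/2}|\le CR^{\mu-1}$, and $|\sigma_{R_0/8}|\le C$ by Caccioppoli's inequality. As $\mu<1$, summation yields $|\sigma_R|\le CR^{\mu-1}$. So $\|DX\|_{q;R}\le CR^{\mu-1}$. Since $q>2$ and $X(0)=0$, Morrey's inequality finishes the proof.
\end{proof}

\subsection{The tangential derivative}
Apply Lemma~\ref{lem:flat} with $W=R$ and $L=CR^\mu$. For small $R$, Proposition~\ref{prop:holder} gives
\begin{equation}\label{coefficient}
\|a-\bar f(y)\|_{1;R}\le C\bigl(R^{\mu\beta}+R^{\mu-\frac1{1+\gamma}}\bigr).
\end{equation}
Both exponents are positive. This is the only place where $K<K_\gamma$ is used.

\begin{prop}\label{prop:expansion}
There are $\alpha>0$, $p\in[c,C]$ and $\sigma\in[-C,C]$ such that
\[
|X(\xi,y)-p\xi-\sigma y|\le C|(\xi,y)|^{1+\alpha}\qquad\text{for }|(\xi,y)|\le c.
\]
\end{prop}

\begin{proof}
Let $R$ be small, and let $Y\in X+H^1_0(B_R)$ solve
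\begin{equation}\label{laminate}
(\bar f(y)Y_\xi)_\xi+Y_{yy}=0.
\end{equation}
The energy estimate, H\"older's inequality, \eqref{reverse} and \eqref{coefficient} give
\begin{equation}\label{comparison}
\|DX-DY\|_{2;R}\le\|(a-\bar f)\phi\|_{2;R}\le\epsilon(R)\,m(R),\qquad\epsilon(R)=CR^\theta,
\end{equation}
for some $\theta=\theta(\beta,\gamma,K)>0$.

Affine functions solve \eqref{laminate}, and so do the $\xi$-derivatives of any solution. Let $\tilde Y$ be $Y$ minus an affine function. Caccioppoli's inequality and local boundedness \cite[Chapter~8]{GT} bound all $\partial_\xi^j\tilde Y$ in the interior. The equation then bounds $\tilde Y_{yy}$ and $\tilde Y_{\xi yy}$, and interpolation in $y$ bounds $\tilde Y_{\xi y}$. Thus
\[
\sup_{B_{R/2}}|D^2Y|\le CR^{-1}\inf_{v\in\R^2}\|DY-v\|_{2;R}.
\]
Put $E(R)=\inf_{v\in\R^2}\|DX-v\|_{2;R}$. Together with \eqref{comparison}, the last estimate gives
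\begin{equation}\label{excess}
E(\kappa R)\le C\kappa E(R)+C\kappa^{-1}\epsilon(R)m(R),\qquad0<\kappa\le1/2.
\end{equation}

We next bound $m(\kappa R)$ from below. The negative part of $Y_\xi$ is a subsolution of \eqref{laminate}, and it is at most $|Y_\xi-\phi|$ because $\phi\ge0$. By local boundedness and \eqref{comparison}, $Y_\xi\ge-C\epsilon(R)m(R)$ in $B_{3R/4}$. Apply Harnack's inequality to $Y_\xi+C\epsilon(R)m(R)$, and use the doubling property in \eqref{reverse}. We obtain
\[
\inf_{B_{R/2}}Y_\xi\ge c\,m(R/2)-C\epsilon(R)m(R)\ge\bigl(c-C\epsilon(R)\bigr)m(R).
\]
Using \eqref{comparison} once more, we find $c_3>0$, independent of $\kappa$, such that
\begin{equation}\label{lowerMean}
m(\kappa R)\ge c_3m(R)\qquad\text{whenever }\epsilon(R)\le c_3\kappa.
\end{equation}

The ratio $e(R)=E(R)/m(R)$ is bounded by \eqref{reverse}. By \eqref{excess} and \eqref{lowerMean},
\[
e(\kappa R)\le C_1\kappa\,e(R)+C_1\kappa^{-1}\epsilon(R).
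\]
Fix $\kappa$ with $C_1\kappa\le\kappa^{1/2}$. Then fix a small $R_1$ with $\epsilon(R_1)\le c_3\kappa$, and put $R_j=\kappa^{j-1}R_1$. Iteration gives $e(R_j)\le CR_j^{\alpha_1}$ with $\alpha_1=\min\{\theta,1/2\}/2$. Moreover,
\[
\left|\frac{m(R_{j+1})}{m(R_j)}-1\right|\le\kappa^{-1}e(R_j),\qquad\frac{m(R_{j+1})}{m(R_j)}\ge c_3.
\]
Since $c\le m(R_1)\le C$, the numbers $m(R_j)$ stay between two positive constants and converge to some $p\in[c,C]$. Hence $E(R_j)\le CR_j^{\alpha_1}$. The means of $DX$ on $B_{R_j}$ therefore converge to a bounded vector $(p,\sigma)$, and
\[
\|DX-(p,\sigma)\|_{2;R}\le CR^{\alpha_1}\qquad(R\le R_1).
\]
By \eqref{reverse}, the same function is bounded in the norm $\|\cdot\|_{q;R}$. Interpolation gives $\|DX-(p,\sigma)\|_{q';R}\le CR^\alpha$ for $q'=(2+q)/2$ and some $\alpha>0$. Morrey's inequality gives the assertion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:plane}]
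Let $(t,y)$ be close to the origin and put $\xi=u_t(t,y)$. Then $\xi$ is small, since $u\in C^{1,\alpha_0}$, and $t=X(\xi,y)$. Proposition~\ref{prop:expansion} gives
\[
|t-p\xi-\sigma y|\le C(|\xi|+|y|)^{1+\alpha}.
\]
As $p\ge c$, we first get $|\xi|\le C|(t,y)|$. We then get \eqref{tangential} with $A=1/p$ and $b=-\sigma/p$. Proposition~\ref{prop:reduction} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:transport}]
By \cite{C92}, the Brenier potential $u$ is strictly convex and locally $C^{1,\alpha_0}$ in $D$, and it is an Aleksandrov solution of $\det D^2u=\rho/\rho^*(Du)$. The function $\rho^*(Du)$ is locally H\"older continuous. On a sufficiently small section around any point, the right side is therefore a constant multiple of a layered density of contrast less than $K_\gamma$. Theorem~\ref{thm:plane} bounds $D^2u$ from above near that point, and the equation bounds it from below.
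\end{proof}

\section{Interior \texorpdfstring{$C^{1,1}$}{C1,1} estimate for small contrast}
We use two results for densities with values in $[1,1+\epsilon_0]$.

The first is Caffarelli's theorem \cite{C90b}: for each $p<\infty$, solutions with constant boundary values satisfy interior $W^{2,p}$ estimates if $\epsilon_0\le\epsilon_0(n,p)$. The resulting $C^{1,1-n/p}$ estimate bounds the inradius of $S_h$ from below. Since $|S_h|\le Ch^{n/2}$, it also bounds the diameter from above. Put $\eta=\gamma/18$. For $\epsilon_0\le\epsilon_0(n,\gamma)$ we thus have
\begin{equation}\label{round}
B_{ch^{1/2+\eta}}(x_0)\subset S_h\subset B_{Ch^{1/2-\eta}}(x_0).
\end{equation}

The second is the gradient estimate of Guti\'errez and Nguyen \cite{GN11} for the linearized equation. Let $v$ be a smooth convex function on a convex domain comparable to the unit ball, constant on the boundary, with $1\le\det D^2v\le1+\epsilon_0$ and $\epsilon_0\le\epsilon_0(n)$. Let $\zeta$ be a bounded smooth solution of $v^{ij}\zeta_{ij}=0$, where $(v^{ij})=(D^2v)^{-1}$. Then at the minimum point $z_0$ of $v$,
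\begin{equation}\label{GN}
|D\zeta(z_0)|+\sup_{0<|z-z_0|\le c}\frac{|\zeta(z)-\zeta(z_0)-D\zeta(z_0)\cdot(z-z_0)|}{|z-z_0|^{3/2}}\le C\sup|\zeta|.
\end{equation}
Passing to a section gives the same estimate at any other interior point.

Take $K(n,\gamma)=1+\epsilon_0$, with $\epsilon_0\le1$ small enough for \eqref{round}, \eqref{GN} and the interior $C^{1,1/2}$ estimate. Fix $x_0$ and use the coordinates \eqref{shear}. After composing $T_h$ with a rotation, we may assume that it preserves the hyperplane $\Pi=\{y=0\}$. For a positive definite matrix $Q$ write $|x|_Q=(x\cdot Qx)^{1/2}$.

\begin{prop}\label{prop:twoRadii}
There is $\theta>0$ such that for each $h\le c$ there is a positive definite matrix $Q_h$ with $\det Q_h=1$, $c|T_hx|\le|x|_{Q_h}\le C|T_hx|$, and
\begin{equation}\label{approximation}
|\partial_eu(x)-e\cdot Q_hx|\le Ch^{1/2+3\theta}|e|_{Q_h}\qquad\text{for }e\in\Pi,\ |x|_{Q_h}\le ch^{1/2+2\theta}.
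\end{equation}
\end{prop}

\begin{proof}
Put $U(z)=h^{-1}u(\sqrt h\,T_h^{-1}z)$ and $S=\{U<1\}$, so that $B_{c_0}\subset S\subset B_{C_0}$. Let $F$ be the density of $U$. The coordinate $z_n$ is a multiple of $y$, so $\bar f$ becomes a function $\bar F(z_n)$.

Apply Lemma~\ref{lem:flat} with $L=\operatorname{diam}S_h$ and $W=\sup_{S_h}|y|$. By \eqref{round} and the choice of $\eta$, the quantity $LW^{-1/(1+\gamma)}$ is bounded by a positive power of $h$. Hence, for some $\theta>0$,
\[
\|F-\bar F\|_{L^1(S)}\le C\bigl(L^\beta+L^{1+\gamma}W^{-1}+LW^{\delta-1}\bigr)\le Ch^{9n\theta}.
\]
We may replace $\bar F$ by a smooth function of $z_n$ with values in $[1,K]$ and keep this bound. Let $v$ solve $\det D^2v=\bar F(z_n)$ in $S$ with $v=1$ on $\partial S$. By \eqref{stability}, $|U-v|\le Ch^{9\theta}$. For a unit vector $e$, convexity of $U$ and the $C^{1,1/2}$ estimate for $v$ give
\[
U_e(z)\le\frac{U(z+re)-U(z)}r\le v_e(z)+Cr^{1/2}+Ch^{9\theta}r^{-1},\qquad z\in B_{c_0/2}.
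\]
Taking $r=h^{6\theta}$, we get $|DU-Dv|\le Ch^{3\theta}$ in $B_{c_0/2}$.

Now let $e$ be a unit vector with $e_n=0$. The function $v$ is smooth, and $v^{ij}(v_e)_{ij}=0$ because $\bar F$ depends only on $z_n$. By \eqref{GN},
\begin{equation}\label{flatExpansion}
|Dv_e(0)|\le C,\qquad|v_e(z)-v_e(0)-Dv_e(0)\cdot z|\le C|z|^{3/2}\quad(|z|\le c).
\end{equation}
The outer inclusion in \eqref{round}, applied to $v$, gives $v(z)-v(0)-Dv(0)\cdot z\ge c|z|^{9/4}$. By convexity, $v_e(re)-v_e(0)\ge cr^{5/4}$. So $rv_{ee}(0)\ge cr^{5/4}-Cr^{3/2}$, and a fixed small $r$ gives $v_{ee}(0)\ge c$.

Let $P_h$ be the symmetric matrix of determinant one that agrees with $D^2v(0)$ outside the $(n,n)$ entry. The bounds just proved give $cI\le P_h\le CI$. Since $DU(0)=0$, we have $|v_e(0)|\le Ch^{3\theta}$. Hence \eqref{flatExpansion} yields
\[
|U_e(z)-e\cdot P_hz|\le Ch^{3\theta}\qquad\text{for }|z|\le h^{2\theta}.
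\]
This is \eqref{approximation} with $Q_h=T_h^TP_hT_h$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:small}]
By convexity $S_{h/2}\subset S_h\subset2S_{h/2}$. So the norms defined by $Q_h$ and $Q_{h/2}$ are uniformly comparable, and the matrix $P'=T_h^{-T}Q_{h/2}T_h^{-1}$ lies between $cI$ and $CI$. Subtracting \eqref{approximation} at the heights $h$ and $h/2$ shows that the first $n-1$ rows of $P'$ and $P_h$ differ by at most $Ch^\theta$. Both matrices are symmetric with determinant one, so their $(n,n)$ entries also differ by at most $Ch^\theta$. Therefore
\[
(1-Ch^\theta)Q_h\le Q_{h/2}\le(1+Ch^\theta)Q_h.
\]
Start from a fixed small height $h_1$, at which $cI\le Q_{h_1}\le CI$. Along $h=2^{-j}h_1$ the matrices $Q_h$ converge to a matrix $Q$ with $cI\le Q\le CI$, and $|Q_h-Q|\le Ch^\theta$. For these heights \eqref{approximation} gives
\[
|\partial_eu(x)-e\cdot Qx|\le Ch^{1/2+3\theta}|e|\qquad\text{for }e\in\Pi,\ |x|\le ch^{1/2+2\theta}.
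\]
This is \eqref{tangential} with $\alpha=2\theta/(1+4\theta)$, and Proposition~\ref{prop:reduction} applies.
\end{proof}

\section{A singular solution at the critical contrast}\label{sec:example}
\begin{proof}[Proof of Theorem~\ref{thm:example}]
Let $K=K_\gamma$, so that $\mu=1/(1+\gamma)$ in \eqref{parameters}. Define
\[
w(\xi,y)=
\begin{cases}
-\re\,(|y|+i\xi)^{1+\mu},&|\xi|\le k|y|,\\
\re\,(|\xi|/k+iky)^{1+\mu},&|\xi|\ge k|y|.
\end{cases}
\]
Both expressions vanish on the rays $|\xi|=k|y|$, because $(1+\mu)\vartheta=\pi/2$. At $(k,1)$ both have $\xi$-derivative
\[
\lambda=(1+\mu)\cos^{1-\mu}\vartheta.
\]
So $w\in C^1(\R^2)$, and $w$ is locally $C^{1,1}$ away from the origin. The power of order $\mu-1$ has positive real part in each closed sector. Hence
\[
c|z|^{\mu-1}\le w_{\xi\xi}\le C|z|^{\mu-1}.
\]
Also $w_{yy}=-w_{\xi\xi}$ in the first sector and $w_{yy}=-Kw_{\xi\xi}$ in the second. Thus $w$ is strictly convex and superlinear in $\xi$, and concave in $y$.

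The function
\[
v(t,y)=\sup_{\xi\in\R}\bigl(t\xi-w(\xi,y)\bigr)
\]
is a supremum of convex functions of $(t,y)$, so it is convex. The map $(\xi,y)\mapsto(w_\xi,y)$ is a homeomorphism of the plane, locally bi-Lipschitz away from the origin. It sends the first sector onto $\{|t|\le\lambda|y|^\mu\}$. At $t=w_\xi$ we have $Dv=(\xi,-w_y)$. So $v$ is $C^1$, it is locally $C^{1,1}$ away from the origin, and almost everywhere
\[
\det D^2v=-\frac{w_{yy}}{w_{\xi\xi}}=
\begin{cases}
1,&|t|<\lambda|y|^\mu,\\
K,&|t|>\lambda|y|^\mu.
\end{cases}
\]
Moreover $v(t,y)\ge v(0,y)=|y|^{1+\mu}$, and $v(t,0)>0$ for $t\ne0$. Put
\[
U(x)=\lambda^{-1}v(\lambda x_1,x_n)+\frac12\sum_{1<i<n}x_i^2.
\]
This function is $C^1$ and convex, and it is locally $C^{1,1}$ outside $\{x_1=x_n=0\}$. The gradient maps that subspace into itself, so it carries no Monge-Amp\`ere mass. Hence $U$ is an Aleksandrov solution with density $f^0$. Since $U$ vanishes only at the origin, $\Omega=\{U<1\}$ is bounded, and $u^0=U-1$ has the stated form on the $x_n$-axis.

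By \eqref{stability}, $u^\varepsilon\to u^0$ uniformly as $\varepsilon\to0$. If $D^2u^\varepsilon$ were bounded on $B_r$ along a sequence $\varepsilon\to0$, then $u^0$ would be $C^{1,1}$ near the origin, which it is not.
\end{proof}

After their interfaces are cut off outside $\Omega$, the densities $f^\varepsilon$ are layered with $N=2$ and a bound $M$ independent of $\varepsilon$. So Theorem~\ref{thm:plane} fails at $K=K_\gamma$. For $n=2$ the map $DU$ is the Brenier map from $f^0$ on $(DU)^{-1}(B_1)$ to Lebesgue measure on $B_1$, so Corollary~\ref{cor:transport} is sharp as well.

\end{document}
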